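\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,amscd,enumerate}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=27mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\height}{height}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\bx}{\mathbf x}
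\newcommand{\bz}{\mathbf z}
\newcommand{\bg}{\mathbf g}
\newcommand{\bt}{\mathbf t}

\begin{document}

\title{A characteristic free proof of the Canonical Element Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{13D22, 13B22, 13C14, 14H40}

\begin{abstract}
Tavanfar showed that the Canonical Element Theorem would have a characteristic free proof if a certain localization problem had a characteristic free solution. We give a characteristic free proof with no such hypothesis. The same argument produces weakly functorial balanced big Cohen-Macaulay algebras, and it proves simultaneously the theorems of Hochster--Huneke and of Bhatt on the absolute integral closure of a complete local domain. Neither the Frobenius map nor perfectoid methods are used. Their place is taken by a partial fraction decomposition of algebraic functions modulo an arbitrary integer.
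\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(R,\fm)$ be a Noetherian local ring of dimension $d$. This paper gives proofs of the following two theorems that do not depend on the characteristic of $R$ or of $R/\fm$.

\smallskip
\textbf{Canonical Element Theorem (CE Property):} Let $\bx$ be a system of parameters of $R$. If $\phi_\bullet$ is a chain map from the Koszul complex $K_\bullet(\bx;R)$ to the minimal free resolution of $R/\fm$ which induces the surjection $R/(\bx)\to R/\fm$, then $\phi_d\neq0$.

\textbf{Big Cohen-Macaulay Algebra Theorem:} There is an $R$-algebra $B$ with $\fm B\ne B$ on which every system of parameters of $R$ is a regular sequence.
\smallskip

The CE Property implies the Monomial Theorem, the Direct Summand Theorem and the Improved New Intersection Theorem, and these implications are characteristic free (\cite[Remarks (2.2)(7), Theorem (2.6)]{Ho83}, \cite[Theorem 1]{Ho73}).

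Both theorems are known, by proofs that change with the characteristic. For rings containing a field they are due to Hochster \cite{Ho83} and to Hochster and Huneke \cite{HH92,HH95}, and they rest on the Frobenius map. In mixed characteristic, after Heitmann's work in dimension three \cite{He02}, they were obtained by Andr\'e \cite{An18,An20} with perfectoid spaces; see also \cite{Bh18}. Later Bhatt \cite{Bh20} proved that the absolute integral closure of an excellent domain is Cohen-Macaulay modulo $p$, using prismatic cohomology and a $p$-adic Riemann--Hilbert functor. As far as we know, all previous proofs in mixed characteristic and arbitrary dimension use perfectoid or prismatic methods.

The problem of finding a characteristic free proof is the subject of Tavanfar's paper \cite{Ta}. His main theorem \cite[Theorem 5.1]{Ta} gives such a proof of the CE Property on the condition that one of two assertions about excellent factorial local domains has a characteristic free proof: that the CE Property passes to localizations, or that it implies a stronger variant introduced there. Under a further condition, concerning Hochster's modification module, he also obtains big Cohen-Macaulay modules \cite[Corollary 5.2]{Ta}.

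In Section \ref{SecMain} we solve the problem unconditionally. Theorem \ref{ThmCE} is the CE Property for every local ring. Theorem \ref{ThmBig} gives balanced big Cohen-Macaulay algebras, rather than modules, together with weak functoriality. Theorem \ref{ThmPlus} recovers the main theorems of \cite{HH92} and \cite{Bh20} for complete local domains by one argument. Tavanfar's two assertions then become consequences (Corollary \ref{CorAll}). We stress that the novelty, as in \cite{Ta}, concerns the proofs and not the truth of these statements. Our route is different from that of \cite{Ta} and does not use linkage.

By \emph{characteristic free} we mean that one argument treats all local rings. It passes through finitely generated $\ZZ$-algebras and works modulo a positive integer $n$, which need not be prime and may or may not vanish in the ring. There is no Frobenius map, no normalized trace and no almost ring theory. The substantial results that we quote are Cohen's structure theorem, Popescu's theorem, de Jong's semistable alteration of families of curves and the basic theory of Picard schemes.

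Here are the main steps. We write $A^+$ for the absolute integral closure of a domain $A$.

\begin{enumerate}[(i)]
\item In Section \ref{SecCurves} we use multiplication by $n$ on Jacobians to kill certain classes of $H^1(\cO)$ modulo $n$ by an alteration. This idea is Bhatt's \cite{Bh15}.
\item An alteration is not a finite cover. Proposition \ref{PropApprox} repairs this: a function modulo a high power of $n$ on a projective scheme agrees modulo $n$ with an element integral over the base. Together with (i) this yields the partial fraction decomposition
\[
A[x,x^{-1}]^+=A[x]^++A[x^{-1}]^++nA[x,x^{-1}]^+,
\]
which is unique modulo $n$ up to constants (Theorem \ref{ThmPartial}).
\item Hence $A[x]^+/n$ is an $A$-module direct summand of $A[x,x^{-1}]^+/n$, and so $x$ is a non-zerodivisor on $A[x]^+$ modulo \emph{every} ideal of $A$ containing $n$. Applied to each variable of a polynomial ring in turn, this produces regular sequences, and Zariski's Main Theorem carries them to all domains of finite type over $\ZZ$.
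\end{enumerate}

The use of the projective line in (iii) is in the spirit of Gabber's approach to the Gersten conjecture; see \cite{CHK}.

\section{Preliminaries}

Rings are commutative with identity. The term \emph{local ring} includes the Noetherian condition; other rings need not be Noetherian. For a module or sheaf $M$ and an integer $n$ we put $M/n:=M/nM$. An \emph{arithmetic domain} is a domain finitely generated over $\ZZ$; it need not contain $\ZZ$. An \emph{arithmetic scheme} is an integral scheme quasi-projective over $\ZZ$. These rings and schemes are excellent, and their closed points have finite residue fields.

\subsection{Preliminaries on absolute integral closures and big Cohen-Macaulay algebras}

Let $A$ be a subring of an algebraically closed field $\Omega$. Then $A^+$ denotes the integral closure of $A$ in $\Omega$. Its formation commutes with localization. It is the intersection of the valuation rings $W$ of $\Omega$ containing $A$, and consequently $nA^+=\bigcap_W nW$.

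\begin{rem}\label{RemExtend}
Let $B$ be a normal domain with algebraically closed fraction field. Every homomorphism $A\to B$ extends to $A^+$. Indeed, choose a prime $\fq$ of $A^+$ lying over the kernel, and embed $A^+/\fq$ in $\Frac(B)$ over $A$. The image is integral over $B$, so it lies in $B$.
\end{rem}

A sequence $\bx$ is \emph{weakly regular} on $M$ if each of its terms is a non-zerodivisor on $M$ modulo the preceding ones, and \emph{regular} if also $\bx M\neq M$. An algebra over a local ring is \emph{big Cohen-Macaulay} if some system of parameters is regular on it, and \emph{balanced} if all of them are.

\begin{rem}\label{RemBig}
Let $B$ be a big Cohen-Macaulay algebra over $(R,\fm)$.
\begin{enumerate}[(i)]
\item The $\fm$-adic completion of $B$ is balanced \cite[Corollary 8.5.3]{BH}.
\item For every system of parameters $\bx$ and all $i>0$ we have $H_i(\bx;B)=0$. This holds because the grade of an ideal on a module, defined by Koszul homology, depends only on the radical of the ideal \cite[Section 9.1]{BH}.
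\end{enumerate}
\end{rem}

\subsection{Preliminaries on semistable curves}

An \emph{alteration} is a projective, surjective, generically finite morphism of integral schemes. A \emph{semistable curve} is a flat projective morphism $f:\cC\to S$ whose geometric fibers are connected reduced curves with at worst nodes.

\begin{rem}\label{RemCurves}
We use the following standard facts, in which $f:\cC\to S$ is a semistable curve over a Noetherian scheme.
\begin{enumerate}[(i)]
\item We have $f_*\cO_\cC=\cO_S$, the sheaf $R^1f_*\cO_\cC$ is locally free, and both direct images commute with arbitrary base change.
\item The group $\Pic^0(\cC/S)$ is a semi-abelian scheme whose Lie algebra is $R^1f_*\cO_\cC$, functorially in $\cC$ \cite[9.4, Theorem 1 and 8.4, Theorem 1]{BLR}.
\item If $S$ is integral and normal, a homomorphism between the generic fibers of two semi-abelian $S$-schemes extends uniquely over $S$ \cite[Proposition I.2.7]{FC}.
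\end{enumerate}
\end{rem}

\begin{defi}
A \emph{curve fibration} is a projective surjective morphism $X\to S$ of arithmetic schemes whose generic fiber has dimension one. A \emph{semistable alteration} of it is a commutative square
\[
\begin{CD}\cC@>>>X\\ @VfVV @VVV\\ S'@>>>S\end{CD}
\]
in which the horizontal maps are alterations, $S'$ is normal, and $f$ is a semistable curve with smooth generic fiber.
\end{defi}

\begin{thm}[{de Jong \cite[Theorems 2.4 and 5.9]{dJ}}]\label{ThmDJ}
Every curve fibration has a semistable alteration.
\end{thm}

No assumption on the generic fiber is needed, since it becomes smooth and geometrically connected once $X$ and $S$ are replaced by their normalizations in suitable finite extensions of their function fields. Note also that the base change of a semistable alteration along an alteration $S''\to S'$, with $S''$ normal, is again a semistable alteration.

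\subsection{Preliminaries on descent to arithmetic domains}

The next lemma is a version, for all characteristics at once, of Hochster's finiteness theorem (cf. \cite[Section 8.4]{BH}). It uses Popescu's theorem \cite{Po}: a regular homomorphism of Noetherian rings is a filtered colimit of smooth ones.

\begin{lem}\label{LemDescent}
Let $R$ be a complete local domain, let $E$ be a finitely generated $\ZZ$-algebra, and let $E\to R$ be a homomorphism taking $\bx=x_1,\ldots,x_d\in E$ to a system of parameters. Then there is a factorization $E\to D\to R$, with $D$ an arithmetic domain, such that $\bx$ is part of a system of parameters of $D_\fn$ for every maximal ideal $\fn$ containing $\bx$.
\end{lem}

\begin{proof}
By Cohen's structure theorem $R=P/\fp$, where $P$ is a regular local ring and $\ZZ\to P$ is a regular homomorphism. Put $h:=\height(\fp)$, so that $\dim P=h+d$. By prime avoidance we lift $\bx$ to a part of a system of parameters of $P$, again written $\bx$, and complete it to a system of parameters by elements $\bg=g_1,\ldots,g_h$ of $\fp$. Then $\fp$ is minimal over $(\bg)$. Let $\bz=z_1,\ldots,z_{h+d}$ generate the maximal ideal of $P$.

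Write $E=\ZZ[X_1,\ldots,X_d,Y_1,\ldots,Y_s]/(r_1,\ldots,r_m)$ with $X_i\mapsto x_i$, and lift $E\to R$ to a map $\ZZ[X,Y]\to P$ with $X_i\mapsto x_i$. The $r_j$ map into $\fp$. So there are $\sigma\in P\setminus\fp$ and $N\ge1$ such that, in $P$,
\begin{equation}\label{EqDescent}
\sigma r_j^N\in(\bg),\qquad z_i^N\in(\bg,\bx)\qquad\text{for all }i,j.
\end{equation}
By Popescu's theorem, $\ZZ[X,Y]\to P$ factors through a smooth $\ZZ$-algebra $P'$ containing preimages of $\bg,\bz,\sigma$ for which \eqref{EqDescent} holds. Let $\mathfrak M\supseteq\fp'$ be the contractions to $P'$ of the maximal ideal and of $\fp$, and let $\fq\subseteq\fp'$ be a minimal prime of $\bg P'$. Then $\height(\fq)\le h$. As $\sigma\notin\fq$, all $r_j$ lie in $\fq$, and $E\to R$ factors through $P'/\fq$.

The $z_i$ are linearly independent modulo the square of the maximal ideal in $P$, hence also in the regular local ring $P'_{\mathfrak M}$. A prime $\mathfrak N$ with $\fq+(\bx)\subseteq\mathfrak N\subseteq\mathfrak M$ contains $\bz$, so $\height(\mathfrak N)\ge h+d$ and $\height(\mathfrak N/\fq)\ge d$. Choose $\tau\notin\mathfrak M$ lying in all minimal primes of $\fq+(\bx)$ that are not contained in $\mathfrak M$. Then $D:=(P'/\fq)[1/\tau]$ maps to $R$, and every prime of $D$ containing $\bx$ has height at least $d$. The assertion follows.
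\end{proof}

\section{Two applications of semistable curves}\label{SecCurves}

The first half of the next proof is Bhatt's argument from \cite[Section 2.1]{Bh15}. We repeat it for an arbitrary integer.

\begin{prop}\label{PropKill}
Let $X\to S$ be a curve fibration, $N\ge1$ an integer and $\xi\in H^1(X,\cO_X)$. Suppose that $\xi$ vanishes on an open set $U$ which contains a closed subset of $X$ dominating $S$. Then there is an alteration $\cC\to X$ such that $\xi$ maps to zero in $H^1(\cC,\cO_\cC/N)$.
\end{prop}

\begin{proof}
Choose a semistable alteration $\cC_1\to S_1$. Let $\Gamma_1$ be its geometric generic fiber, $J$ the Jacobian of $\Gamma_1$, and $\iota_1:\Gamma_1\to J$ an Abel--Jacobi map. Pull back the isogeny $[N]:J\to J$ along $\iota_1$, and normalize a reduced irreducible component. This gives a smooth connected curve $\Gamma_2$, a finite surjection $\pi:\Gamma_2\to\Gamma_1$ and a map $\iota_2:\Gamma_2\to J$ with $\iota_1\pi=[N]\iota_2$. On $\Pic^0(J)$ we get $\pi^*\iota_1^*=N\iota_2^*$. Since $\iota_1^*:\Pic^0(J)\to\Pic^0(\Gamma_1)$ is an isomorphism, $\pi^*=N\psi$ for a homomorphism $\psi:\Pic^0(\Gamma_1)\to\Pic^0(\Gamma_2)$.

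The objects $\Gamma_2,\pi,\psi$ are defined over a finite extension $k_2$ of the function field of $S_1$. Let $S_2$ be the normalization of $S_1$ in $k_2$, and let $X_2$ be the normalization of $\cC_1$ in $k_2(\Gamma_2)$. Take a semistable alteration $f:\cC\to S'$ of $X_2\to S_2$. On generic fibers the $S'$-morphism $\rho:\cC\to\cC_1\times_{S_1}S'$ factors through $\pi$. By Remark \ref{RemCurves}(iii), the map induced by $\rho$ on $\Pic^0$ is therefore $N$ times a homomorphism defined over all of $S'$. Passing to Lie algebras, we find that the image of $\xi$ in $H^0(S',R^1f_*\cO_\cC)$ is divisible by $N$. This remains true after any base change.

The preimage in $\cC$ of the given closed subset contains a closed point of the generic fiber of $f$. We make the base change to the normalization of the closure of this point. Thus we may assume that $f$ has a section $\sigma$ whose image lies over $U$.

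Let $\bar\xi\in H^1(\cC,\cO_\cC/N)$ be the image of $\xi$. By Remark \ref{RemCurves}(i), the Leray spectral sequence gives an exact sequence
\[
0\to H^1(S',\cO_{S'}/N)\xrightarrow{f^*}H^1(\cC,\cO_\cC/N)\to H^0\big(S',R^1f_*(\cO_\cC/N)\big).
\]
By the divisibility just proved, $\bar\xi$ maps to zero on the right. So $\bar\xi=f^*\zeta$ for some $\zeta$, and $\zeta=\sigma^*\bar\xi=0$ because $\xi|_U=0$.
\end{proof}

If $c\in H^0(Y,\cO_Y/N)$ and $y:\Spec W\to Y$ is a morphism, we write $c(y)\in W/N$ for the pullback of $c$.

\begin{lem}\label{LemConstant}
Let $R$ be an arithmetic domain, $Y$ a projective $R$-scheme with geometrically connected fibers, and $c\in H^0(Y,\cO_Y/N)$. Let $W$ be a valuation ring with algebraically closed fraction field $K$. If $y,y':\Spec W\to Y$ induce the same homomorphism $R\to W$, then $c(y)=c(y')$.
\end{lem}

\begin{proof}
Regard $W$ as an $R$-algebra. By properness the $W$-points and the $K$-points of the $R$-scheme $Y$ are the same. Any two closed points of the connected projective scheme $Y_K$ are joined by a chain of integral curves. So we may assume that $y$ and $y'$ come from $K$-points of a smooth connected projective curve $\Gamma$ mapping to $Y_K$.

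The map $\Gamma\to Y_K$ has a model $\Gamma_0\to Y_{K_0}$ over a finitely generated subfield $K_0\subseteq K$ containing the image of $R$. Since $W$ is a valuation ring, $K_0=\Frac(A_0)$ for a finitely generated $R$-subalgebra $A_0\subseteq W$. Embed $\Gamma_0$ in some $\PP^m_{K_0}$, and let $X$ be its closure in $\PP^m_{A_0}\times_RY$. Let $\cC\to S'$ be a semistable alteration of the curve fibration $X\to\Spec A_0$.

As $K$ is algebraically closed and $S'$ is proper over $A_0$, the map $\Spec W\to\Spec A_0$ lifts to $S'$. We obtain a semistable curve $\cC_W$ over $W$ with a map to $Y$, and $\cC_K\to\Gamma$ is surjective. Hence $y$ and $y'$ lift to sections of $\cC_W$. By Remark \ref{RemCurves}(i) we have $H^0(\cC_W,\cO/N)=W/N$, so the pullback of $c$ takes the same value on both sections.
\end{proof}

\section{Partial fractions in absolute integral closures}\label{SecPartial}

\subsection{From alterations to integral extensions}

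Let $Y$ be an integral scheme, projective over an arithmetic domain, and put $R:=H^0(Y,\cO_Y)$. Then $R$ is an arithmetic domain, and $Y\to\Spec R$ is projective and surjective, with geometrically connected fibers by Zariski's connectedness theorem. Let $\Omega$ be an algebraic closure of the function field of $Y$. For each valuation ring $W$ of $\Omega$ containing $R$, the generic point extends uniquely to $y_W:\Spec W\to Y$.

\begin{prop}\label{PropApprox}
Let $n\ge1$ and $k\ge\dim R+2$, and let $c\in H^0(Y,\cO_Y/n^k)$. Then there is $b\in R^+$ such that $b\equiv c(y_W)\pmod{nW}$ for every valuation ring $W$ of $\Omega$ containing $R$.
\end{prop}

We construct a monic polynomial all of whose roots are close to $c$, by repeatedly taking a highly divisible power and correcting the coefficients. This device goes back to the patching argument of Fekete and Szeg\H{o} \cite{FS}. For related arguments in mixed characteristic see \cite{He97} and \cite{Wi}.

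\begin{proof}
If $n=0$ in $R$, take $b=c$. So assume $n\ne0$ in $R$.

\textbf{Step 1: The inductive statement.} A \emph{test point} of a scheme is a morphism to it from $\Spec W$, where $W$ is a valuation ring with algebraically closed fraction field in which $n\neq0$. Let $F\subseteq\Spec R[1/n]$ be closed. A test point of $Y$ \emph{lies over} $F$ if the kernel of $R\to W$ belongs to $F$. For $1\le j\le k$, we call a monic polynomial $g\in R[1/n][T]$ of positive degree \emph{$j$-close over $F$} if the following holds: for every test point $y$ of $Y$ over $F$, all roots of $g$ in $\Frac(W)$ lie in $W$ and are congruent to $c(y)$ modulo $n^jW$. We prove by induction on $e$:
\begin{equation}\label{EqClaim}
\text{if $0\le e\le k-1$ and $\dim F<e$, then some polynomial is $(k-e)$-close over $F$.}
\end{equation}
This suffices. Indeed, we may take $e=k-1$ and $F=\Spec R[1/n]$, and then any root $b\in\Omega$ of a $1$-close polynomial lies in $\bigcap W=R^+$ and has the required property.

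If $F$ is empty, in particular if $e=0$, take $g=T$. Now let $F\ne\emptyset$ and put $j:=k-e$, so that $1\le j<k$.

\textbf{Step 2: The choice of a smaller closed set.} Let $\fp_1,\ldots,\fp_s\subset R$ be the generic points of $F$. Put $R_\alpha:=R/\fp_\alpha$ and $R_F:=R/\bigcap_\alpha\fp_\alpha$, and let $\overline R_\alpha$ be the normalization of $R_\alpha$. By the finiteness of normalization there is $\gamma\in R\setminus\bigcup\fp_\alpha$ with
\begin{equation}\label{EqConductor}
\gamma\prod\nolimits_\alpha\overline R_\alpha\subseteq R_F .
\end{equation}
Let $Z_\alpha\subseteq Y$ be the reduced closure of a closed point of the fiber over $\fp_\alpha$. It is an alteration of $\Spec R_\alpha$. By Serre vanishing it carries a line bundle with $H^1=0$. The dual bundle has a non-zero global section, because $Z_\alpha$ is generically finite over an affine scheme. Multiplying by this section and by $\gamma$, we identify our line bundle with a non-zero ideal sheaf
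\[
\cL_\alpha\subseteq\gamma\cO_{Z_\alpha},\qquad H^1(Z_\alpha,\cL_\alpha)=0 .
\]
The annihilator of $\cO_{Z_\alpha}/\cL_\alpha$ in $R$ strictly contains $\fp_\alpha$. By prime avoidance there is $a\in R\setminus\bigcup\fp_\alpha$ with $a\cO_{Z_\alpha}\subseteq\cL_\alpha$ for all $\alpha$. The set $F':=F\cap V(a)$ has dimension less than $e-1$. By induction there is a polynomial $g$, of degree $m$ say, which is $(j+1)$-close over $F'$.

\textbf{Step 3: Taking a power of $g$.} In this step and the next we fix $\alpha$ and write $Z:=Z_\alpha$ and $\cL:=\cL_\alpha$. Cover $Z$ by finitely many non-empty affine open sets $U_i=\Spec O_i$, and put $O_{il}:=\cO_Z(U_i\cap U_l)$. Lift $c|_{U_i}$ to $c_i\in O_i$. In the polynomial ring in $T$ over the function field of $Z$ put
\[
t_i:=\frac{T-c_i}{n^j},\qquad h:=\frac{g}{n^{jm}}=t_i^m+n\big(u_{i1}t_i^{m-1}+\cdots+u_{im}\big),
\]
where $u_{ir}\in O_i[1/n]$. Since $j<k$, we have $t_i-t_l\in nO_{il}$.

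Let $S_i$ be the image of $O_i$ in $Q_i:=(O_i/aO_i)[1/n]$. We claim that the images of the $u_{ir}$ in $Q_i$ are integral over $S_i$. It is enough to check this modulo each minimal prime $\fq$ of $Q_i$. Let $W$ be a valuation ring of an algebraic closure of $\Frac(Q_i/\fq)$ which contains the image of $O_i$. It defines a test point over $F'$. By the choice of $g$, the roots of $h$, as a polynomial in $t_i$, lie in $nW$. So all $u_{ir}$ map into $W$, and the claim follows.

Thus $S_i':=S_i[u_{i1},\ldots,u_{im}]\subseteq S_i[1/n]$ is a finite $S_i$-module. Choose $\kappa$ so that $n^\kappa$ kills the $n$-power torsion of $\cO_Z/a\cO_Z$. Then
\begin{equation}\label{EqTorsion}
n^\kappa O_{il}\cap aO_{il}[1/n]\subseteq aO_{il}.
\end{equation}
Choose $\kappa'\ge\kappa$ with $n^{\kappa'}S_i'\subseteq n^\kappa S_i$ for all $i$, and put $N:=n^{\kappa'}$. In any ring, if two elements are congruent modulo $n^r$ with $r\ge1$, then their $n$-th powers are congruent modulo $n^{r+1}$. Consequently
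\begin{equation}\label{EqOverlap}
t_i^{mN}-t_l^{mN}\in n^\kappa O_{il}[t_i],
\end{equation}
and the image of $h^N-t_i^{mN}$ in $Q_i[t_i]$ lies in $n^{\kappa'}S_i'[t_i]\subseteq n^\kappa S_i[t_i]$. The latter means that we can write
\begin{equation}\label{EqPower}
h^N=t_i^{mN}+n^\kappa v_i+w_i,\qquad v_i\in O_i[t_i],\quad w_i\in aO_i[1/n][t_i],
\end{equation}
with $v_i$ and $w_i$ of degree less than $mN$.

\textbf{Step 4: Correcting the coefficients.} Let $\cP$ be the sheaf of polynomials on $Z$ defined by $\cP|_{U_i}=\bigoplus_{0\le r<mN}\cL\,t_i^r$. It is well defined because $t_i-t_l\in O_{il}$. The successive quotients of its filtration by degree are isomorphic to $\cL$, so $H^1(Z,\cP)=0$.

By \eqref{EqOverlap} and \eqref{EqPower}, the coefficients of $w_i-w_l$ with respect to $t_i$ lie in $n^\kappa O_{il}\cap aO_{il}[1/n]$. By \eqref{EqTorsion} and the choice of $a$, they are sections of $\cL$. So $(w_i-w_l)$ is a \v Cech cocycle with values in $\cP$. Hence there are $w_i'\in\cP(U_i)$ such that $w:=w_i-w_i'$ does not depend on $i$.

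Put $R_\alpha':=H^0(Z,\cO_Z)$, a module finite extension domain of $R_\alpha$. The coefficients of $w$ with respect to $T$ lie in $\bigcap_i\gamma O_i[1/n]=\gamma R_\alpha'[1/n]$. Therefore $g_\alpha:=g^N-n^{jmN}w$ is a monic polynomial with
\begin{equation}\label{EqCongruence}
g_\alpha\in g^N+\gamma R_\alpha'[1/n][T].
\end{equation}
Moreover $n^{-jmN}g_\alpha=t_i^{mN}+n^\kappa v_i+w_i'$ is a monic element of $O_i[t_i]$ for each $i$. Every test point $z$ of $Z$ factors through some $U_i$. So all roots of $g_\alpha$ at $z$ lie in $W$ and are congruent to $c(z)$ modulo $n^jW$.

\textbf{Step 5: Returning to $R$.} Let $G_\alpha$ be the norm of $g_\alpha$ from $\Frac(R_\alpha')[T]$ to $\Frac(R_\alpha)[T]$. It is a product, possibly with repetitions, of polynomials $\sigma(g_\alpha)$, where the $\sigma:R'_\alpha\to R_\alpha^+$ are $R_\alpha$-embeddings. By \eqref{EqCongruence},
\[
G_\alpha\in g^{M}+\gamma\overline R_\alpha[1/n][T]
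\]
for some $M\geq 1$ with $\deg G_\alpha=mM$. Replacing each $G_\alpha$ by a power, we may assume that $M$ does not depend on $\alpha$. By \eqref{EqConductor}, the tuple $(G_\alpha)_\alpha$ is a monic polynomial over $R_F[1/n]$. Lift it to a monic polynomial $G\in R[1/n][T]$.

We check that $G$ is $j$-close over $F$. Let $y:\Spec W\to Y$ be a test point over $F$. Then $R\to W$ factors through some $R_\alpha$, and it extends to $R_\alpha^+$ by Remark \ref{RemExtend}. A root $\tau$ of $G$ in $\Frac(W)$ is thus a root of the image of $g_\alpha$ under some $R$-algebra homomorphism $R_\alpha'\to W$. As $Z_\alpha\to\Spec R_\alpha'$ is proper and surjective, this homomorphism comes from a test point $z$ of $Z_\alpha$. By Step 4, $\tau\in W$ and $\tau\equiv c(z)\pmod{n^jW}$. Finally $c(z)=c(y)$ by Lemma \ref{LemConstant}. This proves \eqref{EqClaim}.
\end{proof}

\subsection{The decomposition and its consequences}

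Let $A$ be any domain and $x$ an indeterminate. Inside an algebraic closure $\Omega$ of $\Frac(A)(x)$ we put
\[
B_0:=A[x]^+,\qquad B_\infty:=A[x^{-1}]^+,\qquad B_*:=A[x,x^{-1}]^+=B_0[x^{-1}].
\]

\begin{thm}\label{ThmPartial}
Let $n$ be a positive integer.
\begin{enumerate}[(i)]
\item $B_*=B_0+B_\infty+nB_*$.
\item If $u\in B_0$, $v\in B_\infty$ and $u-v\in nB_*$, then there is $b\in A^+$ with $u-b\in nB_0$ and $v-b\in nB_\infty$.
\end{enumerate}
\end{thm}

\begin{proof}
Each assertion involves finitely many elements and equations of integral dependence, so we may assume that $A$ is arithmetic. Put $k:=\dim A+3$. For a finite extension $L\subseteq\Omega$ of $\Frac(A)(x)$, let $X$ be the normalization of $\PP^1_A$ in $L$. Then $X\to\Spec A$ is a curve fibration. For a scheme over $\PP^1_A$, the subscripts $0$ and $\infty$ denote the preimages of $\Spec A[x]$ and $\Spec A[x^{-1}]$.

(i) Let $w\in B_*$, and choose $L$ containing $w$. Then $w$ is a function on $X_0\cap X_\infty$, and its Mayer--Vietoris boundary is a class $\xi\in H^1(X,\cO_X)$. This class vanishes on $X_\infty$, which contains the preimage of the section $x=\infty$. By Proposition \ref{PropKill}, $\xi$ dies in $H^1(\cC,\cO_\cC/n^k)$ for some alteration $\cC\to X$. By the Mayer--Vietoris sequence of $\cC$ there are
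\[
c_0\in H^0(\cC_0,\cO/n^k),\quad c_\infty\in H^0(\cC_\infty,\cO/n^k)\qquad\text{with}\quad w=c_0+c_\infty\ \text{ on }\cC_0\cap\cC_\infty .
\]
Embed the function field of $\cC$ in $\Omega$ over $L$. The scheme $\cC_0$ is projective over $A[x]$, and its ring of global functions is a finite extension of $A[x]$, of dimension $k-2$. So Proposition \ref{PropApprox} applies to $c_0$ and gives an element $u\in B_0$. In the same way $c_\infty$ gives an element $v\in B_\infty$. For every valuation ring $W$ of $\Omega$ containing $A[x,x^{-1}]$ we then have $w-u-v\in nW$. Hence $w-u-v\in nB_*$.

(ii) Write $u-v=nw$. By (i), applied to $n^k$, we have $w\in u'+v'+n^kB_*$ with $u'\in B_0$ and $v'\in B_\infty$. Replacing $u$ by $u-nu'$ and $v$ by $v+nv'$, we may assume that $u-v=n^kw'$ with $w'\in B_*$. Choose $L$ containing $u,v,w'$. Then $u$ and $v$ glue to a section $c\in H^0(X,\cO_X/n^k)$. The ring $H^0(X,\cO_X)$ is a finite extension of $A$, so Proposition \ref{PropApprox} gives an element $b\in A^+$. It satisfies $u-b\in nW$ whenever $W\supseteq A[x]$, and $v-b\in nW$ whenever $W\supseteq A[x^{-1}]$. This is the assertion.
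\end{proof}

\begin{rem}
Theorem \ref{ThmPartial} computes the cohomology of $\cO/n$ on the absolute integral closure of $\PP^1_A$. It can also be deduced from known theorems on killing cohomology by finite covers: from \cite{Bh12} in prime characteristic, which uses the Frobenius map, and from \cite[Theorem 1.11]{Bh20} in mixed characteristic, which uses the Riemann--Hilbert functor of Bhatt and Lurie. We have used neither.
\end{rem}

\begin{cor}\label{CorRegular}
Let $A$ be any domain, and let $I$ be any ideal of $A$ containing the image of a positive integer $n$.
\begin{enumerate}[(i)]
\item The map $B_0/n\to B_*/n$ has an $A^+$-linear left inverse.
\item The element $x$ is a non-zerodivisor on $B_0/IB_0$.
\item The indeterminates $T_1,\ldots,T_r$ form a weakly regular sequence on $B/IB$, where $B:=A[T_1,\ldots,T_r]^+$.
\end{enumerate}
\end{cor}

\begin{proof}
(i) By Remark \ref{RemExtend}, the $A^+$-algebra map $A^+[x^{-1}]\to A^+$ with $x^{-1}\mapsto0$ extends to a homomorphism $\varepsilon:B_\infty\to A^+$. Given $w\in B_*$, write $w\equiv u+v\pmod{nB_*}$ with $u\in B_0$ and $v\in B_\infty$, and set
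\[
\pi(w):=u+\varepsilon(v)\in B_0/n .
\]
If $u+v\in nB_*$, then Theorem \ref{ThmPartial}(ii) gives $b\in A^+$ with $u-b\in nB_0$ and $v+b\in nB_\infty$, whence $u+\varepsilon(v)\in nB_0$. So $\pi$ is well defined on $B_*/n$. It is $A^+$-linear, and $\pi(u)=u$ for $u\in B_0$.

(ii) Suppose that $xu=\sum a_iu_i$ with $a_i\in I$ and $u,u_i\in B_0$. Dividing by $x$ and applying $\pi$, we get $u=\sum a_i\pi(u_i/x)$ in $B_0/n$. As $n\in I$, it follows that $u\in IB_0$.

(iii) For each $i$, apply (ii) to the domain $A[T_l:l\ne i]$, its ideal $(I,T_1,\ldots,T_{i-1})$ and $x=T_i$.
\end{proof}

\section{The main results}\label{SecMain}

We treat arithmetic domains first, and then pass to arbitrary local rings by Lemma \ref{LemDescent}.

\begin{prop}\label{PropArithmetic}
Let $\fn$ be a maximal ideal of an arithmetic domain $D$, and let $n$ be a positive integer whose image lies in $\fn$. Then every system of parameters $\bt=t_1,\ldots,t_r$ of $D_\fn/n$ is a regular sequence on $D_\fn^+/n$. In particular, $D_\fn^+$ is a big Cohen-Macaulay $D_\fn$-algebra.
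\end{prop}

\begin{proof}
Multiplying by units, we may assume that the $t_i$ come from $D$. Let $\Lambda$ be the image of $\ZZ$ in $D$, and map $A:=\Lambda[T_1,\ldots,T_r]$ to $D$ by $T_i\mapsto t_i$. Let $\fn_A$ be the contraction of $\fn$. The maximal ideal $\fn$ is minimal over $(n,\bt)$, so $A\to D$ is quasi-finite at $\fn$. By Zariski's Main Theorem, $D_\fn$ is a localization of a module finite $A$-subalgebra $D'\subseteq D$.

Since $D$ is flat over the principal ideal domain $\Lambda$, we have
\[
\dim D_\fn=\dim\Lambda_{\fn\cap\Lambda}+r=\dim A_{\fn_A}.
\]
This forces $A\to D'$ to be injective. Hence $D'^+=A^+$, and $D_\fn^+$ is a localization of $A^+$. By Corollary \ref{CorRegular}(iii), applied to $\Lambda$ and the ideal $n\Lambda$, the sequence $\bt$ is weakly regular on $D_\fn^+/n$. By lying over, $\fn D_\fn^+\ne D_\fn^+$.

For the last assertion, note that such an $n$ exists because $D/\fn$ is finite. The sequence $n,\bt$, with $n$ omitted if it is zero in $D$, is a system of parameters of $D_\fn$ which is regular on the domain $D_\fn^+$.
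\end{proof}

\begin{thm}\label{ThmCE}
Every local ring $(R,\fm)$ satisfies the CE Property.
\end{thm}

\begin{proof}
The statement is trivial if $\dim R=0$, so assume that $\dim R\ge1$.

\textbf{Step 1: The equations of a counterexample.} A \emph{bad triple} $(\bx,F_\bullet,\phi_\bullet)$ over a ring $S$ consists of
\begin{itemize}
\item a sequence $\bx=x_1,\ldots,x_d$ in $S$ with $d\ge1$;
\item a complex $F_\bullet$ of finite free $S$-modules in degrees $0,\ldots,d$, with $F_0=S$, such that the image $\fa$ of $F_1\to F_0$ lies in $\sqrt{(\bx)}$;
\item a chain map $\phi_\bullet:K_\bullet(\bx;S)\to F_\bullet$ with $\phi_0=\mathrm{id}$ and $\phi_d=0$.
\end{itemize}
Bad triples are preserved by arbitrary base change, and each is defined over a finitely generated subring. If $\bz$ is any further sequence, then tensoring with $K_\bullet(\bz;S)$ turns a bad triple for $\bx$ into one for $\bx,\bz$.

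Suppose that the CE Property fails for $R$. Truncating the resolution and multiplying the chain map by a unit, we get a bad triple over $R$ in which $\bx$ is a system of parameters.

\textbf{Step 2: Reduction to an arithmetic domain.} By base change to $\widehat R/\fp$, where $\fp$ is a prime with $\dim\widehat R/\fp=\dim R$, we may assume that $R$ is a complete local domain. The triple comes from a bad triple over a finitely generated subring $E$. Factor $E\to D\to R$ as in Lemma \ref{LemDescent}. The ideal $\bx D$ is proper, so it lies in a maximal ideal $\fn$. Put $S:=D_\fn$, and extend $\bx$ to a system of parameters of $S$. By Step 1, and after changing notation, we have a bad triple $(\bx,F_\bullet,\phi_\bullet)$ over $S$ in which $\bx=x_1,\ldots,x_d$ is a full system of parameters.

\textbf{Step 3: The contradiction.} By Proposition \ref{PropArithmetic} and Remark \ref{RemBig}(ii), the complex $K_\bullet(\bx;S^+)$ is a resolution of the non-zero module $S^+/\bx S^+$. A power of $\fa$ kills this module, so there is $b\in S^+\setminus\bx S^+$ with $\fa b\subseteq\bx S^+$. The map $H_0(F_\bullet)=S/\fa\to S^+/\bx S^+$ given by $b$ lifts to a chain map $\theta_\bullet:F_\bullet\to K_\bullet(\bx;S^+)$.

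Now $\theta_\bullet\phi_\bullet$ and multiplication by $b$ are two chain maps $K_\bullet(\bx;S)\to K_\bullet(\bx;S^+)$ which agree on $H_0$. So they are homotopic. In degree $d$ the homotopy gives $b-\theta_d\phi_d(1)\in\bx S^+$. Since $\phi_d=0$, this contradicts the choice of $b$.
\end{proof}

\begin{rem}
In \cite{Ta} the wish is also expressed to avoid non-Noetherian rings. Two kinds occur in the proof of Theorem \ref{ThmCE} and of the results it uses. Absolute integral closures serve as unions of module finite extensions; for instance, Step 3 involves only finitely many elements of $S^+$. Valuation rings serve to test integral dependence.
\end{rem}

In the next proof we assemble algebras over finitely generated subrings by a reduced product, as in the ultraproduct constructions of Aschenbrenner and Schoutens \cite{AS} and of Gabber.

\begin{thm}\label{ThmBig}
Every local ring has a balanced big Cohen-Macaulay algebra. Moreover, every local homomorphism $R\to R'$ of complete local domains extends to a homomorphism $B\to B'$, where $B$ and $B'$ are balanced big Cohen-Macaulay algebras over $R$ and $R'$, respectively.
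\end{thm}

\begin{proof}
The first assertion follows from the second, applied to the identity map of $\widehat R/\fp$ with $\fp$ as in Step 2 above. For the second, fix systems of parameters $\bx$ of $R$ and $\bx'$ of $R'$. Consider the pairs $\lambda=(E,E')$ of finitely generated subrings $E\subseteq R$ and $E'\subseteq R'$ such that $E$ contains $\bx$, $E'$ contains $\bx'$ and the image of $E$, and $\bx$ maps into $\sqrt{\bx'E'}$. These pairs form a directed set, and they exhaust $R$ and $R'$.

Fix $\lambda$. By Lemma \ref{LemDescent} we factor $E\to D\to R$, and then $D\otimes_EE'\to D'\to R'$. Choose a maximal ideal $\fn'$ of $D'$ containing $\bx'$. Its contraction $\fn$ to $D$ is maximal, as $D'/\fn'$ is finite, and it contains $\bx$. Let $B_\lambda$ be the $\fn$-adic completion of $D_\fn^+$, and let $B_\lambda'$ be the $\fn'$-adic completion of $(D'_{\fn'})^+$. By Proposition \ref{PropArithmetic} and Remark \ref{RemBig}(i), $\bx$ is regular on the $E$-algebra $B_\lambda$, and $\bx'$ is regular on the $E'$-algebra $B'_\lambda$. By Remark \ref{RemExtend}, the local map $D_\fn\to D'_{\fn'}$ extends to a map $B_\lambda\to B'_\lambda$, which is compatible with $E\to E'$.

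Now form
\[
C:=\varinjlim_\lambda\prod_{\mu\ge\lambda}B_\mu\ \longrightarrow\ C':=\varinjlim_\lambda\prod_{\mu\ge\lambda}B'_\mu ,
\]
the transition maps being the projections. Then $C$ is an $R$-algebra, $C'$ is an $R'$-algebra, and the map extends $R\to R'$. Weak regularity is preserved by products and by directed colimits of algebras, and so is the condition $1\notin(\bx)$. Hence $\bx$ is regular on $C$, and likewise $\bx'$ on $C'$. By Remark \ref{RemBig}(i), the completions of $C$ and $C'$ at the maximal ideals of $R$ and $R'$ are the required algebras.
\end{proof}

\begin{thm}\label{ThmPlus}
Let $(R,\fm)$ be a complete local domain, and let $n$ be a positive integer whose image lies in $\fm$. Then every system of parameters $\bt=t_1,\ldots,t_r$ of $R/n$ is a regular sequence on $R^+/n$.
\end{thm}

\begin{proof}
Lift $\bt$ to $R$. By lying over, $\fm R^+\ne R^+$. Suppose that $t_iu=nv_0+\sum_{1\le l<i}t_lv_l$ in $R^+$. Replacing $R$ by a module finite extension domain, which is again complete and local, we may assume that $u$ and all $v_l$ lie in $R$. Let $E$ be the subring generated by these elements and $\bt$. Apply Lemma \ref{LemDescent} to $E$ and the system of parameters $n,\bt$, with $n$ omitted if it is zero. Let $\fn$ be a maximal ideal of $D$ containing the contraction of $\fm$.

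Then $\bt$ is part of a system of parameters of $D_\fn/n$, so $u\in(n,t_1,\ldots,t_{i-1})D_\fn^+$ by Proposition \ref{PropArithmetic}. The map $D\to R$ extends to $D_\fn$, and then to $D_\fn^+\to R^+$ by Remark \ref{RemExtend}. Hence $u\in(n,t_1,\ldots,t_{i-1})R^+$.
\end{proof}

Finally we return to \cite{Ta}. A local ring of dimension $d$ has the \emph{Strong Canonical Element Property} if $x_1^{w-1}\eta_{(\fq,x_1^w)}\neq0$ for every system of parameters $x_1,\ldots,x_d$, every ideal $\fq$ of height $d-1$ containing $x_2,\ldots,x_d$, and every $w\ge1$. Here $\eta_\fa$ is Hochster's canonical element with respect to $\fa$ \cite[Section 3]{Ho83}.

\begin{cor}\label{CorAll}
The following statements have characteristic free proofs.
\begin{enumerate}[(i)]
\item The Monomial Theorem, the Direct Summand Theorem and the Improved New Intersection Theorem.
\item Every local ring has the Strong Canonical Element Property.
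\item Both assertions that are assumed in \cite[Theorem 5.1]{Ta}.
\end{enumerate}
\end{cor}

\begin{proof}
Part (i) follows from Theorem \ref{ThmCE} by the implications recalled in the introduction. In \cite[Corollary 4.19]{Ta}, part (ii) is deduced in a characteristic free way from the existence of balanced big Cohen-Macaulay algebras, which is Theorem \ref{ThmBig}. The two assertions in (iii) conclude that certain local rings have the Strong Canonical Element Property, or the CE Property. By (ii) and Theorem \ref{ThmCE}, all local rings have both.
\end{proof}

\end{document}
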